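\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\mean}{\mathsf{m}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\img}{\operatorname{img}}
\renewcommand{\phi}{\varphi}
\newcommand{\qed}{\nolinebreak\hspace{\stretch{1}}$\Box$}
\newcommand{\fin}{\nolinebreak\hspace{\stretch{1}}$\lhd$}

\begin{document}

\title{Equidistribution of joinings under off-diagonal polynomial flows of arbitrary locally compact groups}
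\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a locally compact second countable group $G$ act on a probability space, preserving the measure, and let $\phi_1,\dots,\phi_k:\R\to G$ be products of one-parameter subgroups evaluated at polynomial times. We prove that the averages
\[\frac1T\int_0^T f_1(\phi_1(t)x)\cdots f_k(\phi_k(t)x)\,dt\]
converge in $L^2$ for all bounded $f_i$. Hence every joining of $G$-systems equidistributes under the associated off-diagonal flow. Austin proved this for nilpotent Lie groups and asked about general Lie groups. Under a unipotence condition on the curves, automatic in the nilpotent case, we also identify the limit. It is the only invariant coupling in the closed convex hull of the orbit of the initial joining under the group generated by the flow and the diagonal.
\end{abstract}

\tableofcontents

\parskip 7pt
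\parindent 0pt

\section{Introduction}

Let $G$ be a locally compact second countable (l.c.s.c.) group. A \textbf{$G$-system} is a standard probability space with a jointly measurable, measure-preserving action of $G$. Given $G$-systems $(X_i,\mu_i)$, $0\le i\le k$, the group $G^{k+1}$ acts on the couplings of the $\mu_i$. A \textbf{joining} is a coupling fixed by the diagonal subgroup $\Delta G$. Couplings carry the compact topology of convergence against products of bounded measurable functions of single coordinates.

Starting from a joining $\lambda$ and curves $\phi_1,\dots,\phi_k$ in $G$, we study
\[\lambda_T:=\frac1T\int_0^T\vec\phi(t)_*\lambda\,dt,\qquad\vec\phi:=(e,\phi_1,\dots,\phi_k).\]
Austin \cite{Aus} proved that $\lambda_T$ converges when $G$ is a connected nilpotent Lie group and the $\phi_i$ are polynomial. We will remove all algebraic assumptions on $G$.

A \textbf{polynomial word} is a curve
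\[t\mapsto a_1(p_1(t))\,a_2(p_2(t))\cdots a_m(p_m(t)),\]
where the $a_j:\R\to G$ are continuous homomorphisms and the $p_j$ are real polynomials. If $G$ is a connected Lie group, a smooth curve $r$ is \textbf{regular} if $\Ad r(t)$ and $r'(t)r(t)^{-1}$ are polynomial in $t$. Examples are words in Ad-unipotent subgroups, polynomial maps into nilpotent $G$, and curves in $\mathrm{SL}_n(\R)$ with polynomial entries. A curve is \textbf{admissible} if it is a polynomial word or, when $G$ is a connected Lie group, a pointwise product of polynomial words and regular curves.

\begin{thm}\label{thm:main}
Let $G$ be any l.c.s.c.\ group and let $\phi_1,\dots,\phi_k$ be admissible curves. For every $G$-system $(X,\mu)$ and all $f_1,\dots,f_k\in L^\infty(\mu)$, the averages
\[\frac1T\int_0^T\prod_{i=1}^kf_i(\phi_i(t)x)\,dt\]
converge in $L^2(\mu)$ as $T\to\infty$. Consequently $\lambda_T$ converges for every joining $\lambda$ of $G$-systems.
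\end{thm}

The last assertion follows by taking the joining itself as the system $X$. Conditioning on $X_0$ also gives norm convergence of the averages $A^\lambda_T$ of \cite{Aus}.

In \cite{Aus} a map is called polynomial if repeated differencing makes it trivial. Proposition~\ref{prop:leib} shows that all continuous maps of this kind from $\R$ to a connected Lie group are admissible. So the convergence theorems of \cite{Aus} hold for every connected Lie group, which answers a question from Subsection 10.1 of that paper.

\textbf{Remark}\quad In the nilpotent case the limit is again a joining, but this cannot hold in general. Let $X_0=X_1=G=\mathrm{SU}(2)$, let $\lambda$ be Haar measure on the diagonal, and let $\phi_1$ parametrize a circle subgroup $C$. Under the limit measure $x_1x_0^{-1}$ is uniform on $C$, and the diagonal action moves $C$ to its conjugates. \fin

For regular curves, all the conclusions of \cite[Theorem 1.3]{Aus} survive, and the limit can be characterized. The characterization rests on the following result, which needs no amenability.

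\begin{thm}\label{thm:hull}
Let $G$ be an l.c.s.c.\ group, let $\Delta G\le H\le G^{k+1}$, and let $\lambda$ be a joining of $k+1$ $G$-systems. The closed convex hull of the $H$-orbit of $\lambda$ contains exactly one $H$-invariant coupling, denoted $\lambda^H$.
\end{thm}

Write $\langle S\rangle$ for the closed subgroup generated by $S$.

\begin{thm}\label{thm:regular}
Let $G$ be a connected Lie group. Let $\phi_i:\R\times\R^r\to G$, $1\le i\le k$, be smooth maps such that $\phi_i(0,\cdot)\equiv e$ and such that $\Ad\phi_i$ and $(\partial_t\phi_i)\phi_i^{-1}$ are polynomial in $(t,h)$. Put
\[H_h:=\langle\Delta G\cup\img\vec\phi(\cdot,h)\rangle,\qquad H:=\langle\Delta G\cup\img\vec\phi\rangle.\]
Then for every joining $\lambda$, the averages of $\vec\phi(t,h)_*\lambda$ over $t\in[0,T]$ converge
\begin{enumerate}
\item to $\lambda^{H_h}$ for every $h$, and
\item to $\lambda^H$ for all $h$ outside a countable union of proper subvarieties of $\R^r$.
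\end{enumerate}
\end{thm}

\textbf{Remarks}\quad\textbf{1.}\quad Some assumption such as local compactness is needed in Theorem~\ref{thm:main}. Let $U_t$ be translation by $t$ on $L^2(\R)$, let $m:\R\to\{\pm1\}$ have no Ces\`aro limit, and put $U'_t=mU_tm$ and $v=1_{[0,1]}$. Then $\langle U_tv,U'_t(mv)\rangle=\int_t^{t+1}m$. So some double averages for the two associated Gaussian flows diverge.

\textbf{2.}\quad If $a_1,\dots,a_k$ are one-parameter subgroups of $G$ and $v(t)=\prod_if_i\circ a_i(t)$, then the discrete averages $\frac1N\sum_{n\le N}v(n)$ also converge in $L^2$. Indeed, Theorem~\ref{thm:main} for $G\times\R$ acting on $X\times\R/\mathbb Z$ allows us to weight $v(t)$ by $e^{2\pi int}$, and hence by a Fej\'er kernel. This suffices because $v:\R\to L^2$ is uniformly continuous. \fin

\subsection*{Origins and related work}

Polynomial multiple averages for one flow were treated by Potts \cite{Pot}, and for commuting flows by Austin \cite{AusRd}. Bergelson, Leibman and Moreira \cite{BLM} showed how to transfer such results from discrete to continuous time. In discrete time, Walsh \cite{Wal} proved norm convergence for nilpotent groups. Zorin-Kranich \cite{ZK} extended this to polynomial maps defined on amenable groups, and Liu \cite{Liu} has recently extended it to generalized polynomial exponents and virtually nilpotent groups.

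These theorems do not extend to all discrete groups: Bergelson and Leibman \cite{BL} showed that double averages can diverge for every finitely generated solvable group of exponential growth. Theorem~\ref{thm:main} shows that the situation for connected groups is different. It covers, for instance, the $ax+b$ group, Sol, the Euclidean motion groups and $\mathrm{SL}_n(\R)\ltimes\R^n$.

Some non-nilpotent cases were already accessible. Mozes' theorem on mixing of all orders \cite{Moz} handles mixing actions of semisimple groups when the curves diverge from one another. It can be used for the example of two opposite unipotent subgroups of $\mathrm{SL}_2(\R)$ raised in \cite{Aus}. In that example $H=G^3$, and Theorem~\ref{thm:regular} also identifies the limit, as a product of conditional expectations on the $G$-invariant sets. Huang, Shao and Xiao \cite{HSX} proved pointwise convergence for certain special averages, including one with geodesic and horocycle flows.

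\subsection*{First sketch of the proof}

Differencing need not simplify a polynomial word, so we do not use PET induction. We induct on the number of curves.

Suppose for now that the curves are regular. The inductive hypothesis says that $\phi=(\phi_1,\dots,\phi_k)$ carries the diagonal measure on $X^k$, on average, to a measure $\eta$ invariant under $K=\langle\Delta G\cup\img\phi\rangle$. The averages in Theorem~\ref{thm:main} are asymptotically bounded by the $L^2(\eta)$-norm of $f_1\otimes\cdots\otimes f_k$. We can therefore use the unitary representation of $K$ on $L^2(\eta)$.

Suppose that only the vectors fixed by a normal subgroup $M$ contribute to the averages. Modulo $M$, short pieces of $\phi$ resemble a one-parameter subgroup, so only the vectors fixed by that subgroup contribute. The Mautner phenomenon then enlarges $M$. To justify working modulo $M$ we must exchange an average over $M$ with the average over $t$, and Theorem~\ref{thm:hull} permits this.

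General words also contain rotations. We record their angles in a torus and remove them by bounded corrections, in decreasing order of speed.

Several ingredients have precedents. The Mautner phenomenon and the countability argument of Pugh and Shub \cite{PS} are used in \cite{Aus}. Extracting one-parameter subgroups from short pieces of a curve follows Shah \cite{Sha}, and bounded correcting curves appear in the work of Bersudsky, Shah and Xing \cite{BSX}. Eliminating one function by means of dual functions follows the pattern of \cite{Tao,AusNon,Wal}. Adjoining a torus of automorphisms is a form of the classical semisimple splitting.

\subsection*{Plan of the paper}

Section~\ref{sec:back} collects standard facts. Section~\ref{sec:means} proves Theorem~\ref{thm:hull} and the exchange of averages. Sections~\ref{sec:curves} and~\ref{sec:mautner} analyse admissible curves, and Section~\ref{sec:proof} proves Theorems~\ref{thm:main} and~\ref{thm:regular}. Section~\ref{sec:ques} lists what remains open. The appendix treats polynomial maps defined by differencing.

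\section{Background on actions and Lie groups}\label{sec:back}

Every $G$-system has a compact metric model with a continuous action \cite{Var}, and we always use one.

The Alaoglu--Birkhoff theorem says that, in a unitary representation of any group, the projection of a vector to the invariant subspace lies in the closed convex hull of its orbit. Applying it to finite direct sums gives a net of finitely supported probability measures on the group whose averages converge strongly to this projection in every unitary representation. We call this an \textbf{ergodic net}.

Call an element $V$ of a Lie algebra \textbf{real} if $\ad V$ has only real eigenvalues.

\begin{lem}[Mautner phenomenon]\label{lem:mautner}
Let $\pi$ be a unitary representation of a connected Lie group, and let $\Pi_V$ be the projection onto the vectors fixed by $\exp\R V$. If $V$ is real, then $\Pi_V$ commutes with $\pi$. If $V_1,\dots,V_n$ are real, then $\Pi_{V_1}\cdots\Pi_{V_n}$ is the projection onto the vectors fixed by the exponential of their span.
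\end{lem}

\textbf{Proof}\quad Let $\fr a$ be the smallest ideal modulo which $\Ad\exp\R V$ is relatively compact. Moore's theorem \cite{Moo} states that a vector fixed by $\exp\R V$ is fixed by $\exp\fr a$. If $V$ is real, it is central modulo $\fr a$. So $\fr a+\R V$ is an ideal, and $\Pi_V$ projects onto the fixed vectors of a normal subgroup. This gives the first claim. It follows that the $\Pi_{V_i}$ commute, which gives the second. \qed

Now let $G$ be a connected, simply connected Lie group with Lie algebra $\fr g$. Let $A$ be the identity component of the real Zariski closure of $\Ad G$, and let $\T$ be a maximal compact torus of $A$. It acts on $G$ by automorphisms, and we put $\hat G:=G\rtimes\T$. Since $\T$ lies in the Zariski closure, every $G$-submodule of $\fr g^k$ is $\T$-invariant, and the $G$-fixed vectors in the quotient are $\T$-fixed.

\begin{lem}\label{lem:split}
Every element of $\fr g$ is conjugate under $G$ to a sum $Y+W$, where $Y\in\Lie\T$, the element $W\in\Lie\hat G$ is real, and $[Y,W]=0$.
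\end{lem}

\textbf{Proof}\quad The elliptic part $Y$ in the real Jordan decomposition of $\ad V$ generates a relatively compact subgroup of $A$, so it is conjugate under $A$ into $\Lie\T$. The algebra $\Lie A$ is the sum of its derived algebra and the centralizer of $\T$. The derived algebra lies in $\ad\fr g$, because a linear Lie algebra and its algebraic hull have the same derived algebra. So the conjugation can be done by $\Ad G$. Once $Y\in\Lie\T$, we have $Y(V)=0$, and $W=V-Y$ has the required properties. \qed

We also need a bound on oscillation.

\begin{lem}\label{lem:omin}
Fix $n$ and finitely many functions $t^ae^{q(t)+i\beta(t)}$, with $a\in\mathbb Z_{\ge0}$ and $q,\beta\in\R[t]$. There is a constant $C$ with the following property. Let $g:I\to\C^n$ be any combination of these functions with constant vector coefficients, on an interval $I$ where each $\beta$ varies by at most $1$. Then each real coordinate of $g$ is piecewise monotone with at most $C$ pieces. The same holds for $g/|g|$ if $g$ has no zeros.
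\end{lem}

\textbf{Proof}\quad Pick $t_0\in I$ and absorb the numbers $e^{i\beta(t_0)}$ into the coefficients. Sine and cosine are then needed only on $[-1,1]$, so all these $g$ belong to one family definable in $\R_{\mathrm{an},\exp}$. That structure is o-minimal \cite{DM}. In a family definable in an o-minimal structure, the number of intervals of monotonicity is bounded. \qed

\section{Invariant means on correlation functions}\label{sec:means}

In this section $G$ is any l.c.s.c.\ group, and $\T$ is any torus acting continuously on it by automorphisms. Fix a torus $\Theta$ and continuous homomorphisms $\alpha:\R^d\to\Theta$ and $\tau_1,\dots,\tau_k:\Theta\to\T$. We call $(\tau_i)$ the \textbf{twist}. Let $\Gamma$ be $\R^d\times G^k$ with the product
\[(s,g)(s',g')=\big(s+s',\,(\tau_i(\alpha s')(g_i)\,g'_i)_i\big).\]
Let $\chi(s,g)=s$, and identify $\ker\chi$ with $G^k$. The torus $\T$ acts diagonally on $\Gamma$ by automorphisms, fixing $s$. A subgroup preserved by this action is \textbf{stable}. In the \textbf{untwisted case}, $d=0$ and the tori are trivial, so $\Gamma=G^k$.

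For a $G$-system $(X,\mu)$, the group $\Gamma$ acts on $Z:=\Theta\times X^k$ by
\[(s,g)(\theta,x)=\big(\theta+\alpha s,\,(\tau_i(\theta)(g_i)\,x_i)_i\big).\]
Write $\theta_z$ for the first coordinate of $z\in Z$. For $x\in X$ and $F\in C(Z)$, put
\[z_x:=(0,x,\dots,x),\qquad RF(x):=F(z_x),\qquad c_F(\gamma):=\int R(F\circ\gamma)\,d\mu.\]
As $X$ and $F$ vary, the functions $c_F$ form a vector space, as one sees from product systems. Let $\A$ be its uniform closure. It is the closed span of the \textbf{correlation functions}
\begin{equation}\label{eq:corr}
c(s,g)=w(\alpha s)\int\prod_{i=1}^kf_i(g_ix)\,d\mu(x),
\end{equation}
with $w$ a character of $\Theta$ and $f_i\in L^\infty(\mu)$. So $\A$ does not depend on the twist. It is preserved by left translations, and its members are right-invariant under $\Delta G$.

A \textbf{mean on} a subgroup $K\le\Gamma$ is a functional on $\A$ that is a pointwise limit of a net of finitely supported probability measures on $K$. These form a compact convex set on which $K$ acts by left translation. For each $X$, a mean $\mean$ defines a probability measure $\eta$ on $Z$ by $\int F\,d\eta=\mean(c_F)$, and every $X$-marginal of $\eta$ is $\mu$. The mean is $K$-invariant exactly when all these measures are.

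\begin{lem}\label{lem:fibre}
Let $\eta$ be a $K$-invariant probability measure on $Z$.
\begin{enumerate}
\item Let $\Theta'$ be a quotient of $\Theta$, and let $B:\Theta'\to K$ be a continuous map whose values all induce the same translation of $\Theta'$. Then $z\mapsto B(\theta_z)z$ preserves $\eta$.
\item Let $K$ be stable and let $\sigma:\Theta\to\T$ be a homomorphism. Then the set $K$ is also a subgroup for the twist $(\sigma\tau_i)$, and it preserves $\eta$ in the corresponding action.
\end{enumerate}
\end{lem}

\textbf{Proof}\quad For (1), let the translation be by $a$, and disintegrate $\eta$ over $\Theta'$. For almost every $\theta$ we have $\gamma_*\eta_\theta=\eta_{\theta+a}$ for a countable dense set of $\gamma\in\img B$. By continuity this holds for all $\gamma\in\img B$, including $B(\theta)$.

In (2), the subgroup property is immediate from stability. For invariance under $(s,g)$, apply (1) to $B(\theta)=(s,\sigma(\theta)(g))$. \qed

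\begin{prop}\label{prop:mean}
A stable subgroup $K$ with $\Delta G\le K\le\Gamma$ has exactly one $K$-invariant mean $\mean_K$. In the untwisted case, $\mean_K$ lies in every nonempty compact convex $K$-invariant set $Q$ of means on $K$.
\end{prop}

\textbf{Proof}\quad We may assume that $K$ is closed. We induct on $k$, for all $G$ at once. If $k=1$, the members of $\A$ are continuous functions of $\alpha s$, and the claim is the existence and uniqueness of Haar measure on the closure of $\alpha\chi(K)$. Let $k\ge2$.

\quad\textbf{Step 1: uniqueness.}\quad By Lemma~\ref{lem:fibre}(2) we may assume that $\tau_k$ is trivial. Take two invariant means and a system $X$, and let $\eta$ be either of the resulting measures. A \textbf{dual function} is a conditional expectation
\[u=\mathsf E_\eta\Big(w'(\theta)\prod_{i<k}h_i(x_i)\,\Big|\,x_k\Big)\in L^\infty(\mu),\]
with $w'$ a character and $h_i\in L^\infty(\mu)$.

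Consider $c$ as in (\ref{eq:corr}). It depends continuously on $f_k\in L^2(\mu)$ in the uniform norm. If $f_k$ is orthogonal to all dual functions of both measures, then both means vanish on $c$. So it suffices to treat $f_k=u$.

An element $(s,g)\in K$ preserves $\eta$ and acts on $x_k$ by $g_k$. Hence
\[u(g_kx_k)=w'(\alpha s)\,\mathsf E_\eta\Big(w'(\theta)\prod_{i<k}h_i\big(\tau_i(\theta)(g_i)x_i\big)\,\Big|\,x_k\Big).\]
Put $\tilde f_i(z)=f_i(x_k)h_i(x_i)$. On $K$ we obtain
\[c(s,g)=(ww')(\alpha s)\int_Zw'(\theta_z)\prod_{i<k}\tilde f_i(\Delta(g_i)z)\,d\eta(z).\]
Now $(Z,\eta)$ is a $G$-system under $\Delta G$, and $w'(\theta_z)$ is invariant, so it can be absorbed into $\tilde f_1$. Thus $c$ agrees on $K$ with a correlation function of $k-1$ coordinates. The two means agree on this function by induction, applied to the projection of $K$.

\quad\textbf{Step 2: existence in a special case.}\quad Assume that we are in the untwisted case. Let $K_i\unlhd K$ be the kernel of the $i$th projection, and suppose that $K=\langle K_1\cup\dots\cup K_k\rangle$.

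Fix $i$. By induction, $Q$ contains a mean $\mean$ that is invariant on the correlation functions omitting coordinate $i$. For every system, $K$ then acts unitarily on $L^2$ of the marginal of $\eta$ on the other coordinates. Let $P$ be the projection onto the $K_i$-invariant vectors there. Average $\mean$ along an ergodic net of $K_i$. Since $K_i$ does not move $x_i$, the integral of $f(x_i)F((x_l)_{l\ne i})$ converges to $\int f\otimes PF\,d\eta$. So the limit is a $K_i$-invariant member of $Q$.

The $K_i$-invariant members of $Q$ thus form a nonempty compact convex set, which is $K$-invariant by normality. Repeating this for $i=1,\dots,k$ gives a $K$-invariant member of $Q$.

\quad\textbf{Step 3: the general untwisted case.}\quad Let $K'=\langle K_1\cup\dots\cup K_k\rangle$ and $N=\{g:\Delta(g)\in K'\}\unlhd G$. Since $\gamma\Delta(\gamma_i)^{-1}\in K_i$ for all $\gamma\in K$, we have
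\[K=K'\Delta G,\qquad\Delta N\le K'\le N^k.\]
By right-invariance, every mean on $K$ is a mean on $K'$. By compactness, it is induced by a mean on $K'$ for the correlation functions of $N$-systems. Apply Step 2 to $(N,K')$ and the preimage of $Q$. We get an invariant mean for $(N,K')$. By Step 1 it is also invariant under conjugation by $\Delta G$. Its image in $Q$ is therefore left-invariant under both $K'$ and $\Delta G$.

\quad\textbf{Step 4: the twisted case.}\quad The group $K^0=K\cap G^k$ acts without twist on $\{0\}\times X^k$. So Step 3 gives a $K^0$-invariant mean on $K^0$, and hence on $K$. The Abelian group $K/K^0$ acts on the compact convex set of $K^0$-invariant means on $K$. It has a fixed point by the Markov--Kakutani theorem. \qed

\textbf{Proof of Theorem~\ref{thm:hull}}\quad Take $(\prod_iX_i,\lambda)$ as the system. The means on $H$ map onto the closed convex hull of the orbit of $\lambda$, affinely, continuously and equivariantly. The image of $\mean_H$ is invariant. Conversely, the preimage of an invariant coupling contains $\mean_H$, by the last assertion of Proposition~\ref{prop:mean}. \qed

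Now let $K$ be as in Proposition~\ref{prop:mean} and let $M\unlhd K$ be stable. Write $\eta_K$ for the measure defined by $\mean_K$, and $P_M$ for the projection of $L^2(\eta_K)$ onto its $M$-invariant vectors.

Adjoin a coordinate $0$ with trivial $\tau_0$, and put $M^+:=(\{e\}\times M)\Delta G$. Disintegrate $\eta_{M^+}$, a measure on $X\times Z$, and define
\[\eta_{M^+}=\int\delta_x\otimes\nu_x\,d\mu(x),\qquad E_MF(x):=\int F\,d\nu_x.\]
The measures $\nu_x$ are $M$-invariant and satisfy $\Delta(g)_*\nu_x=\nu_{gx}$ almost everywhere. In particular,
\begin{equation}\label{eq:E}
E_M(F\circ m)=E_MF\quad(m\in M),\qquad\|E_MF\|_\infty\le\|F\|_\infty.
\end{equation}
By right-invariance, $\mean_{M^+}$ is a mean on $\{e\}\times M$. So $E_MF$ is a weak limit of averages of $R(F\circ m)$ over $m\in M$, along a net independent of $X$ and $F$. Also $\nu_x$ is carried by those $z$ with $\theta_z$ in the closure of $\alpha\chi(M)$.

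\begin{prop}[Exchange of averages]\label{prop:exchange}
For $F\in C(Z)$, the following two functions of $\gamma$ belong to $\A$, and
\begin{align*}
\mean_K\big(\gamma\mapsto\|E_M(F\circ\gamma)\|_2^2\big)&=\|P_MF\|^2_{L^2(\eta_K)},\\
\mean_K\big(\gamma\mapsto\|R(F\circ\gamma)-E_M(F\circ\gamma)\|_2^2\big)&=\|F-P_MF\|^2_{L^2(\eta_K)}.
\end{align*}
\end{prop}

\textbf{Proof}\quad Let $\beta$ be either $\int\delta_{z_x}\otimes\nu_x\,d\mu$ or $\int\nu_x\otimes\nu_x\,d\mu$. Then $(Z^2,\beta)$ is a $G$-system under $\Delta G$. For $\Phi\in C(Z^2)$, the function
\[\gamma\mapsto\int\Phi(\gamma z,\gamma z')\,d\beta(z,z')\]
lies in $\A$. Indeed, if $\Phi$ is a product of characters and functions of single $X$-coordinates, this is a correlation function of $(Z^2,\beta)$, as in Step 1 above. Applying $\mean_K$ to it defines a measure $\bar\beta$ on $Z^2$.

The group $\Gamma\times\Gamma$ is of the same kind as $\Gamma$, with $2k$ coordinates and torus $\Theta^2$. It has the stable subgroup
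\[K_2:=\{(\gamma,\gamma')\in K^2:\gamma M=\gamma'M\},\]
which contains the diagonal copy of $G$. As $X$ varies, the measures $\bar\beta$ come from a mean on $K_2$, because $\int\Phi\,d\bar\beta$ is an iterated limit of averages of $c_\Phi(\gamma m,\gamma m')$. They are invariant under the diagonal copy of $K$. They are also invariant under $\{e\}\times M$, because $\beta$ is and $M$ is normal. So this mean is $\mean_{K_2}$.

On the other hand, consider the relatively independent square of $\eta_K$ over its $M$-invariant sets. It is $K_2$-invariant. It also comes from a mean on $K_2$: average $\mean_K(\gamma\mapsto c_\Phi(\gamma,m\gamma))$ along an ergodic net of $M$. By uniqueness, it equals $\bar\beta$.

Taking $\Phi=F\otimes\bar F$ shows that both $\langle R(F\circ\gamma),E_M(F\circ\gamma)\rangle$ and $\|E_M(F\circ\gamma)\|_2^2$ have mean $\|P_MF\|^2$. Since $\|R(F\circ\gamma)\|_2^2$ has mean $\|F\|^2$, expanding the square completes the proof. \qed

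\section{Admissible curves in Lie groups}\label{sec:curves}

From now on $G$ is a connected, simply connected Lie group, and $\T$ and $\hat G$ are as in Section~\ref{sec:back}. We take
\[\Theta=\Theta_1\times\dots\times\Theta_d,\qquad\alpha s=(s_1\alpha_1,\dots,s_d\alpha_d),\]
where $\alpha_j\in\Lie\Theta_j$ generates a dense one-parameter subgroup. Put $\mathbf t=(t,t^2,\dots,t^d)$ and $\theta(t)=\alpha\mathbf t$. The curve $\theta(t)$ is equidistributed in $\Theta$, since every nontrivial character has a nonconstant polynomial phase along it. We regard $\Gamma$ as a closed subgroup of $\R^d\times\hat G^k$ through
\[(s,g)\mapsto\big(s,(\tau_i(\alpha s)^{-1}g_i)_i\big).\]

\begin{lem}\label{lem:stable}
A closed connected subgroup $M\le\Gamma$ normalized by $\Delta G$ is stable.
\end{lem}

\textbf{Proof}\quad The space $U=[\Delta\fr g,\fr m]\subseteq\fr m$ is a $G$-submodule of $\fr g^k$, so it is $\T$-invariant. Let $x\in\fr m$ and $\tau\in\T$. Then $\tau x-x\in\fr g^k$ and $[\Delta\fr g,\tau x-x]\subseteq U$. So the image of $\tau x-x$ in $\fr g^k/U$ is fixed by $G$, hence by $\T$. This makes $\tau\mapsto\tau x-x+U$ a homomorphism from a torus to a vector space. It vanishes, so $\tau x\in\fr m$. \qed

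\subsection{Models}

We separate the rotations in an admissible curve from its other dependence on $t$.

\begin{dfn}[Model]
A \textbf{model} is a map $\Psi=(\mathbf t,\Psi_1,\dots,\Psi_k):\R\times\Theta\to\Gamma$ in which each $\Psi_i(t,\theta)\in\hat G$ is a finite product of factors of three kinds:
\begin{itemize}
\item regular curves $r(t)$ in $G$;
\item homomorphisms $\kappa(\theta)$ from $\Theta$ to $\T$;
\item curves $\exp(p(t)W)$, with $p\in\R[t]$ and $W\in\Lie\hat G$ real.
\end{itemize}
\end{dfn}

These products form a group. To see that $r^{-1}$ is regular, note that $\det\Ad r$ is a polynomial with polynomial logarithmic derivative, so it is constant. For any map $\Psi$ of $(t,\theta)$ we abbreviate $\Psi(t):=\Psi(t,\theta(t))$.

\begin{lem}\label{lem:model}
For admissible $\phi_1,\dots,\phi_k$ there are $d$, $\Theta$, $\alpha$, a twist and a model $\Psi$ such that $\Psi(t)z_x=(\theta(t),\phi_1(t)x,\dots,\phi_k(t)x)$.
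\end{lem}

\textbf{Proof}\quad Constants are regular. So by Lemma~\ref{lem:split}, each $\phi_i$ is a product of regular curves and curves $\exp(p(t)Y)\exp(p(t)W)$ with $p(0)=0$. Choose $d$ to bound the degrees of these $p$.

For each $j$, list the coefficients of $t^j$ in all the polynomials $p(t)Y$ that occur. This list is a vector $\alpha_j$ in the Lie algebra of a power of $\T$. Let $\Theta_j$ be the closure of the one-parameter subgroup it generates. Then each $\exp(p(t)Y)$ equals $\kappa(\theta(t))$ for a homomorphism $\kappa:\Theta\to\T$.

Let $\tau_i$ be the product of the $\kappa$ occurring in $\phi_i$. Obtain $\Psi_i$ from $\phi_i$ by replacing each $\kappa(\theta(t))$ with $\kappa(\theta)$, and multiplying on the left by $\tau_i(\theta)^{-1}$. The image of $\Psi_i(t,\theta)$ in $\hat G/G=\T$ is $\tau_i(\theta(t))^{-1}$, so $\Psi$ takes values in $\Gamma$. Finally $\Psi_i(t)=\tau_i(\theta(t))^{-1}\phi_i(t)$, which gives the claim. \qed

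All maps of $(t,\theta)$ below are real-analytic and defined for large $t$, and all estimates are uniform in $\theta$. A vector-valued map is \textbf{negligible} if it and all its partial derivatives are $O(t^{-n})$ for every $n$. A map into a Lie group or vector space \textbf{settles} if it has the form $\exp(\varepsilon(t,\theta))B(\theta)$, with $\varepsilon$ negligible and $B$ analytic. We call $B$ its limit. Products, inverses and analytic images of settling maps settle.

A \textbf{monomial} is a function $t^ne^{q(t)}$ with $n\in\mathbb Z_{\ge0}$ and $q\in t\R[t]$. Monomials are totally ordered by growth. Each one is negligible, is a power $t^n$, or grows faster than every power. An \textbf{exponential polynomial} is a finite sum of monomials multiplied by trigonometric polynomials on $\Theta$.

\subsection{Passing to a quotient}

For the rest of this section and the next, assume the following.
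\begin{itemize}
\item[(S1)] $\Psi$ is a model, $K$ is a closed connected group with $\Delta G\le K\le\Gamma$, and $b$ is a settling map into $G^k$ such that $\psi:=b^{-1}\Psi$ takes values in $K$.
\item[(S2)] $M\unlhd K$ is closed and connected, and $0\le j\le d$. The first $j$ coordinates of $\chi$ vanish on $M$. The image $\bar\psi$ of $\psi$ in $L:=K/M$ does not depend on $\theta_{j+1},\dots,\theta_d$.
\end{itemize}
Put $\Theta'=\Theta_1\times\dots\times\Theta_j$, and regard functions on $\Theta'$ as functions on $\Theta$. Let $K^1\ge M$ be the identity component of the subgroup of $K$ on which the first $j$ coordinates of $\chi$ vanish.

Let $\fr e=\R\oplus\Lie\Theta$. For a map $y(t,\theta)$ into a Lie group with Lie algebra $\fr h$, define an operator on $\fr h\oplus\fr e$ by
\[J_y:=\begin{pmatrix}\Ad y&(dy)y^{-1}\\0&I\end{pmatrix}.\]
The product rule gives $J_{yy'}=J_yJ_{y'}$.

\begin{lem}\label{lem:tame}
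There are settling rectangular matrices $\sP,\sQ$, with $\sQ\sP=I$, such that the entries of $\sN:=\sP J_{\bar\psi}$ are exponential polynomials. They can be chosen independent of $\theta_{j+1},\dots,\theta_d$.
\end{lem}

\textbf{Proof}\quad The entries of $J_\Psi$ are exponential polynomials, as one checks factor by factor. The only point needing comment is that a regular $r$ acts polynomially on all of $\Lie\hat G$. For $Y\in\Lie\T$, the derivative of $\Ad(r^{-1})Y$ is $-\Ad(r^{-1})[r'r^{-1},Y]$, which is polynomial.

Let $\delta(\gamma)=\det(\Ad\gamma|_{\fr m})$ for $\gamma\in K$. A composition series of the $G$-module $\fr g$, taken in each coordinate, gives a composition series of the $K$-module $\fr g^k$, because $K\supseteq\Delta G$. This series is $\hat G^k$-invariant, and $K$ acts trivially on $\Lie\Gamma/\fr g^k$. By the Jordan--H\"older theorem, $\delta$ is a product of determinants on some of its factors. So $\delta$ extends to a positive character of $\R^d\times\hat G^k$. This character is constant on regular curves and trivial on tori. Hence $\delta(\Psi)=e^{q(t)}$ for a polynomial $q$.

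Let $n=\dim\fr m$, let $v$ span $\Lambda^n\fr m$, and let
\[\iota:\fr l\oplus\fr e\to\Lambda^{n+1}(\Lie\Gamma\oplus\fr e)\]
be the injection $x\mapsto x\wedge v$. From $\Psi=b\psi$ we get
\[e^{-q}\,(\Lambda^{n+1}J_\Psi)\,\iota=\delta(b)^{-1}(\Lambda^{n+1}J_b)\,\iota\,J_{\bar\psi}.\]
Take $\sP=\delta(b)^{-1}(\Lambda^{n+1}J_b)\iota$. A fixed left inverse of $\iota$ provides $\sQ$. For the last claim, set $\theta_{j+1}=\dots=\theta_d=0$ in $\sP$ and $\sQ$. \qed

\begin{cor}\label{cor:lead}
Let $D$ be a vector field on $\R\times\Theta$ whose coefficients are polynomials in $t$, and put $\xi=(D\bar\psi)\bar\psi^{-1}$. Then either $\xi$ is negligible, or
\[\xi=\omega(t)(V(\theta)+o(1))\]
for a non-negligible monomial $\omega$ and an analytic $V:\Theta'\to\fr l$ with $V\not\equiv0$. If $\xi=O(t^n)$, then its $\theta$-derivatives are $O(t^n)$. If $\xi$ is bounded, then it settles.
\end{cor}

\textbf{Proof}\quad Put $y=J_{\bar\psi}(0,D)=(\xi,D)$. Then $\sP y$ is an exponential polynomial, and $y=\sQ(\sP y)$. If the largest monomial $\omega$ in $\sP y$ grows faster than every power, then $y/\omega$ has a nonzero analytic limit, which lies in $\fr l$. Otherwise $y$ is a polynomial in $t$ with analytic coefficients, plus a negligible term. All the claims follow. \qed

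We call $\omega V$ the \textbf{leading term}. From now on, $D$ is differentiation along the curve $(t,\theta(t))$ and its translates:
\[D:=\partial_t+\sum_{i=1}^dit^{i-1}\partial_{\alpha_i},\qquad\xi:=(D\bar\psi)\bar\psi^{-1}.\]
We compare $\xi$ with $t^{j-1}$, which bounds the speed of $\theta(t)$ in $\Theta'$. Call $\bar\psi$ \textbf{fast} if $\xi$ has a leading term $\omega V$ with $\omega/t^{j-1}\to\infty$. If $\bar\psi$ is not fast, then either $j\ge1$ and $\xi=O(t^{j-1})$, or $j=0$ and $\xi$ is negligible.

\begin{lem}\label{lem:fast}
Suppose that $\bar\psi$ is fast. Then $V$ takes values in $\fr k^1/\fr m$, and every $V(\theta)$ is real. Moreover, locally uniformly in $u\in\R$,
\begin{equation}\label{eq:shift}
\bar\psi\big(t+u/\omega(t)\big)\,\bar\psi(t)^{-1}\exp\big(-uV(\theta(t))\big)\to e\quad\text{as }t\to\infty.
\end{equation}
\end{lem}

\textbf{Proof}\quad For $i\le j$, the $i$th coordinate of $d\chi(\xi)$ is $it^{i-1}=o(\omega)$. This proves the first claim. Between $t$ and $t+u/\omega(t)$, the image of $\theta(\cdot)$ in $\Theta'$ moves by $o(1)$, and $\omega$ changes by a factor $1+o(1)$. So the logarithmic $u$-derivative of $\bar\psi(t+u/\omega(t))$ is $V(\theta(t))+o(1)$. This proves (\ref{eq:shift}).

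Choose $t_n\to\infty$ with $\theta(t_n)\to\theta$. By (\ref{eq:shift}), the restrictions to $\fr l$ of
\[\sQ(t_n)\,\sN\big(t_n+u/\omega(t_n)\big)\,J_{\bar\psi}(t_n)^{-1}\]
converge locally uniformly to $\exp(u\ad V(\theta))$. For $u\in[0,U]$ and large $n$, Lemma~\ref{lem:omin} applies to their matrix coefficients, with a constant independent of $U$. So every matrix coefficient of $\exp(u\ad V(\theta))$ has finitely many intervals of monotonicity on $[0,\infty)$. This excludes non-real eigenvalues. \qed

The next lemma says that a large derivative in a $\Theta_j$-direction cannot be cancelled by the other terms of $\xi$.

\begin{lem}\label{lem:slow}
Suppose that $j\ge1$ and $\xi=O(t^{j-1})$. Then $\zeta:=(\partial_\vartheta\bar\psi)\bar\psi^{-1}$ is bounded for every $\vartheta\in\Lie\Theta_j$.
\end{lem}

\textbf{Proof}\quad By linearity, assume that $\vartheta$ generates a circle of period $1$. If $\zeta$ is unbounded, it has a leading term $\omega(t)\zeta_0(\theta)$ with $\omega\to\infty$. Restrict $J_{\bar\psi}$ and $\sN$ to $\fr l\oplus\R\vartheta$, and write
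\[J=\begin{pmatrix}\Ad\bar\psi&\zeta\\0&1\end{pmatrix}.\]
Since $D$ commutes with $\partial_\vartheta$, we have $D\zeta-[\xi,\zeta]=\partial_\vartheta\xi$. Hence
\begin{equation}\label{eq:DJ}
(DJ)J^{-1}=\begin{pmatrix}\ad\xi&\partial_\vartheta\xi\\0&0\end{pmatrix}=O(t^{j-1}).
\end{equation}

\quad\textbf{Step 1}\quad Expand $\sN=\sum_w\sN_w$ according to the finitely many characters $w$ of $\Theta_j$ that occur. We will find points $y_n\in\R\times\Theta$, with first coordinate tending to infinity, such that
\begin{equation}\label{eq:good}
|\zeta(y_n)|\to\infty,\qquad\sN_w(y_n)J(y_n)^{-1}=O(1)\quad\text{for every }w.
\end{equation}

Choose $h>0$ such that the numbers $c_w=w(h\alpha_j)$ are distinct. The zero set of $\zeta_0$ is null, so we can choose $\theta^*$ with $\zeta_0(\theta^*+lh\alpha_j)\ne0$ for all integers $l\ge0$. Choose $t_n\to\infty$ with $\theta(t_n)\to\theta^*$. Let $y_n(u)$ be the point $(t,\theta(t))$ with $t^j=t_n^j+uh$. As $u$ runs over a bounded interval, $\theta_j$ advances by $uh\alpha_j$, while $\theta_1,\dots,\theta_{j-1}$ move by $o(1)$.

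Define the tuple $g_n(u)=(g_{n,w}(u))_w$ by
\[g_{n,w}(u):=w(uh\alpha_j)^{-1}\,\sN_w(y_n(u))\,J(y_n(0))^{-1}.\]
It never vanishes. By (\ref{eq:DJ}) and Gr\"onwall's inequality, $J(y_n(l))J(y_n(0))^{-1}$ and its inverse are bounded in $n$, for each $l$. Therefore $\sum_wc_w^l\,g_{n,w}(l)$ is bounded in $n$.

The phases of degree $j$ have been removed from $g_n$. So Lemma~\ref{lem:omin} bounds the total variation of $g_n/|g_n|$ on $[0,U]$, for large $n$, by a constant independent of $U$. Pass to a subsequence along which $g_n(l)/|g_n(l)|\to e(l)$ for every integer $l\ge0$. The sequence $e(l)$ has finite variation, so it converges to a unit vector $(e_w)_w$.

Suppose that $|g_n(l)|\to\infty$ for every $l$. Then $\sum_wc_w^l\,e_w(l)=0$ for every $l$, so $\sum_wc_w^l\,e_w\to0$. This is impossible, because the $c_w$ are distinct and so this sequence has mean square $1$. Hence, for some $l$, the sequence $g_n(l)$ is bounded along a subsequence. The corresponding points $y_n=y_n(l)$ satisfy (\ref{eq:good}).

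\quad\textbf{Step 2}\quad By (\ref{eq:good}), the matrices
\[J(y_n+v\vartheta)J(y_n)^{-1}=\sQ(y_n+v\vartheta)\sum_ww(v\vartheta)\,\sN_w(y_n)J(y_n)^{-1}\]
and their $v$-derivatives are bounded, uniformly in $n$ and $v\in[0,1]$. The derivative at $v=0$ shows that $\ad\zeta(y_n)$ is bounded. So $\zeta(y_n)=z_n+O(1)$, with $z_n$ central in $\fr l$ and $|z_n|\to\infty$.

Put $\ell_n(v)=\bar\psi(y_n+v\vartheta)\bar\psi(y_n)^{-1}$. The upper blocks of the matrix above are $\Ad\ell_n(v)$ and $\zeta(y_n+v\vartheta)-\Ad\ell_n(v)\,\zeta(y_n)$. Both are bounded, so
\[\ell_n'(v)\ell_n(v)^{-1}=\zeta(y_n+v\vartheta)=z_n+O(1).\]
Hence the lift of $\ell_n$ to the universal cover $\tilde L$ ends at $\exp(z_n)$ times a bounded element.

But the $\ell_n$ are based loops, and moving $y_n$ continuously shows that they are all homotopic. So their lifts have the same endpoint, and $\exp(z_n)$ is bounded in $\tilde L$. This is a contradiction, because the connected centre of a simply connected Lie group is a closed vector subgroup. \qed

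\begin{cor}\label{cor:correct}
If $\bar\psi$ is not fast, there is a settling map $b_1$ into $K^0=K\cap G^k$, independent of $\theta_{j+1},\dots,\theta_d$, with the following property.
\begin{itemize}
\item If $j\ge1$, the image of $b_1^{-1}\psi$ in $L$ is independent of $\theta_j,\dots,\theta_d$.
\item If $j=0$, then $b_1^{-1}\psi$ takes values in $M$.
\end{itemize}
\end{cor}

\textbf{Proof}\quad The image of $K^0$ in $L$ is the kernel of $L\to\R^d/\chi(M)$, so it is closed. Let $\sigma$ be an analytic section from a neighbourhood of $e$ in this image to $K^0$.

Let $j\ge1$. Write $\theta^{\le j}$ and $\theta^{<j}$ for $\theta$ with the other coordinates set to zero, and put
\[a(t,\theta)=\psi(t,\theta^{\le j})\,\psi(t,\theta^{<j})^{-1}\in K^0.\]
If $\theta_j$ is represented by $\vartheta\in\Lie\Theta_j$, the image $\bar a(t,\theta)\in L$ is the value at $v=1$ of the solution of
\[y'(v)y(v)^{-1}=\big((\partial_\vartheta\bar\psi)\bar\psi^{-1}\big)(t,\theta^{<j}+v\vartheta),\qquad y(0)=e.\]
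By Lemma~\ref{lem:slow} and Corollary~\ref{cor:lead}, the right side differs negligibly from an analytic expression independent of $t$. By the dependence of solutions on parameters, $\bar a$ settles. For a large fixed $t_1$, take
\[b_1(t,\theta)=\sigma\big(\bar a(t,\theta)\bar a(t_1,\theta)^{-1}\big)\,a(t_1,\theta).\]
This is a settling lift of $\bar a$, and the image of $b_1^{-1}\psi$ is $\bar\psi(t,\theta^{<j})$.

If $j=0$, then $\xi$ is negligible, so $\bar\psi$ itself settles. In particular $\mathbf t$ converges modulo $\chi(M)$, which forces $\chi(M)=\R^d$. So $K^0$ maps onto $L$. Choose $a\in K^0$ above the limit of $\bar\psi$, and take $b_1=\sigma(\bar\psi\bar a^{-1})a$. \qed

\section{A Mautner phenomenon for variable directions}\label{sec:mautner}

Keep (S1) and (S2), and suppose that $\bar\psi$ is fast. Lift $V$ to an analytic map $\tilde V:\Theta'\to\fr k^1$. For any system $X$, the formula
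\[S_uz:=\exp\big(u\tilde V(\theta_z)\big)z\]
defines a continuous flow on $Z$ that preserves the fibres over $\Theta'$. It preserves $\eta_K$ by Lemma~\ref{lem:fibre}. It commutes with $P_M$, because $M$ also preserves the fibres, and on each fibre $S_u$ is an element of $K^1$, which normalizes $M$.

\begin{prop}\label{prop:mautner}
There is a closed connected $M'\unlhd K$ with $M\lneq M'\le K^1$ such that, for every system $X$, a vector in $L^2(\eta_K)$ is invariant under both $M$ and $S$ if and only if it is invariant under $M'$.
\end{prop}

\textbf{Proof}\quad The group $K$ acts on $\Theta'$ by a dense group of translations, since $\chi(K)$ contains the points $\mathbf t$. Define
\[V^\gamma(\theta):=\Ad(\gamma)V(\gamma^{-1}\theta),\qquad\fr w(\theta):=\operatorname{span}\{V^\gamma(\theta):\gamma\in K\}\subseteq\fr k^1/\fr m.\]
Then $\fr w(\gamma\theta)=\Ad(\gamma)\fr w(\theta)$. The set where $\dim\fr w$ is maximal is open and invariant, so it is all of $\Theta'$. Thus $\fr w$ is a continuous map to a Grassmannian of subspaces of some dimension $n\ge1$.

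We claim that $\fr w$ is constant. Taking $\gamma=\psi(t,0)$ gives
\[\fr w(\theta(t))=\Ad\bar\psi(t,0)\,\fr w(0).\]
If $v$ spans $\Lambda^n\fr w(0)$, then $(\Lambda^n\sN(t,0))v$ is a nonzero combination of monomials with constant vector coefficients. Divide by the largest monomial and apply $\Lambda^n\sQ(t,0)$. The result has a nonzero limit, so $\fr w(\theta(t))$ converges. Every tail of $\theta(t)$ is dense, and the claim follows. Hence $\fr w$ is a nonzero ideal of $\fr l$. Let $M'$ be the preimage in $K$ of $\langle\exp\fr w\rangle$.

Disintegrate $\eta_K=\int_{\Theta'}\eta_\theta\,d\theta$. Almost every $\eta_\theta$ is $K^1$-invariant, so $K^1/M$ acts unitarily on the $M$-invariant vectors of $L^2(\eta_\theta)$. Let $\Pi$ be the projection onto the vectors of $L^2(\eta_K)$ invariant under $M$ and $S$, and let $\Pi^\gamma$ be its conjugate by $\gamma\in K$. On the $M$-invariant vectors in the fibre over $\theta$, the operator $\Pi^\gamma$ acts as $\Pi_{V^\gamma(\theta)}$.

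For each $\theta$, the map $\gamma\mapsto V^\gamma(\theta)$ is analytic on the connected group $K$. So $V^{\gamma_1}(\theta),\dots,V^{\gamma_n}(\theta)$ span $\fr w$ for almost every $(\gamma_1,\dots,\gamma_n)$. These elements are real. Lemma~\ref{lem:mautner} and Fubini's theorem now give
\[\Pi^{\gamma_1}\cdots\Pi^{\gamma_n}=P_{M'}\]
for almost every tuple. The left side is strongly continuous in the tuple. Letting all $\gamma_i\to e$ gives $\Pi=P_{M'}$. \qed

\section{Proof of the main theorems}\label{sec:proof}

Say that a $K$-valued map $\psi$ is \textbf{equidistributed in $K$} if the Ces\`aro averages of $c(\psi(t))$ converge to $\mean_K(c)$ for every $c\in\A$. For $F\in C(Z)$ put
\[A_T^\psi F:=\frac1T\int_{t_0}^TR(F\circ\psi(t))\,dt,\qquad\rho_\psi(F):=\limsup_{T\to\infty}\|A^\psi_TF\|_2.\]
The choice of $t_0$ is immaterial. If $\psi$ is equidistributed, then $\rho_\psi(F)\le\|F\|_{L^2(\eta_K)}$ by Cauchy--Schwarz. In that case $\rho_\psi$ extends to a continuous seminorm on $L^2(\eta_K)$.

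\begin{prop}\label{prop:step}
Assume (S1), and suppose that $\psi$ is equidistributed in $K$. Then there are a closed connected $M\unlhd K$ and a settling map $b'$ into $G^k$ such that $\psi'=b'^{-1}\Psi$ takes values in $M$ and
\[A^{\psi'}_TF\to E_MF\quad\text{in }L^2(\mu)\]
for every system $X$ and every $F\in C(Z)$.
\end{prop}

\textbf{Proof}\quad We modify $(\psi,M,j)$ repeatedly. We maintain (S1), (S2), equidistribution in $K$, and the following property:
\begin{equation}\label{eq:char}
\text{for every system, }\ \rho_\psi(v)=0\ \text{ whenever }P_Mv=0.
\end{equation}
All of these hold initially with $M=\{e\}$ and $j=d$. By Lemma~\ref{lem:stable}, the results of Section~\ref{sec:means} apply to every group that occurs.

\quad\textbf{Step 1: the fast case.}\quad Fix $u$, and put $t'=t+u/\omega(t)$. By (\ref{eq:shift}),
\[\psi(t')=\varepsilon(t)\exp\big(u\tilde V(\theta(t))\big)\,\psi(t)\,m(t),\]
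with $\varepsilon(t)\to e$ in $K$ and $m(t)\in M$. The measures $\nu_x$ lie over $0\in\Theta'$, so $\psi(t)$ carries them to the fibre over $\theta(t)$. Hence (\ref{eq:E}) gives, for $F\in C(Z)$,
\[\big\|E_M(F\circ\psi(t'))-E_M(F\circ S_u\circ\psi(t))\big\|_\infty\to0.\]
Since $t'-t$ is bounded and $dt'/dt\to1$, replacing $t'$ by $t$ changes the Ces\`aro averages of the first term by $o(1)$. Now replace $E_M$ by $R$ in both terms. Proposition~\ref{prop:exchange} and equidistribution bound the errors, and we obtain
\[\rho_\psi(F-F\circ S_u)\le2\|F-P_MF\|_{L^2(\eta_K)}.\]
By continuity this holds for all $F\in L^2(\eta_K)$. In particular $\rho_\psi(v-v\circ S_u)=0$ for every $M$-invariant $v$. By Proposition~\ref{prop:mautner}, these differences span a dense subspace of the range of $P_M-P_{M'}$. So (\ref{eq:char}) holds for $M'$, and we replace $M$ by $M'$. Condition (S2) persists because $M'\le K^1$.

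\quad\textbf{Step 2: the remaining case.}\quad Take $b_1$ from Corollary~\ref{cor:correct}, let $B:\Theta'\to K^0$ be its limit, and put $UF(z)=F(B(\theta_z)^{-1}z)$. By Lemma~\ref{lem:fibre}, $U$ comes from a transformation preserving $\eta_K$. It commutes with $P_M$ for the same reason as $S_u$ does. Also
\[\big\|R\big(F\circ(b_1^{-1}\psi)(t)\big)-R\big((UF)\circ\psi(t)\big)\big\|_\infty\to0\]
for $F\in C(Z)$. So $b_1^{-1}\psi$ is equidistributed in $K$ and satisfies (\ref{eq:char}). Replace $\psi$ by it. If $j\ge1$, replace $j$ by $j-1$. If $j=0$, stop.

\quad\textbf{Step 3: conclusion.}\quad Each repetition increases $\dim M$ or decreases $j$, so the process stops. At that point $\psi$ takes values in $M$. Hence $E_M(F\circ\psi(t))=E_MF$ for all $t$, and Proposition~\ref{prop:exchange} gives
\[\|E_MF\|_2=\|P_MF\|,\qquad\rho'(F):=\limsup_{T\to\infty}\|A^\psi_TF-E_MF\|_2\le\|F-P_MF\|.\]
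So $\rho'$ extends to a continuous seminorm on $L^2(\eta_K)$ that vanishes on the range of $P_M$. We also have $\rho'(F)\le\rho_\psi(F)+\|P_MF\|$, so by (\ref{eq:char}) it vanishes on $\ker P_M$. Therefore $\rho'=0$. \qed

\begin{prop}\label{prop:equi}
For every model $\Psi$ there are $K$ and $b$ as in (S1) such that $b^{-1}\Psi$ is equidistributed in $K$.
\end{prop}

\textbf{Proof}\quad We induct on the number of coordinates, for all twists at once. With one coordinate, take $K=\Gamma$ and $b=e$. The claim is then the equidistribution of $\theta(t)$.

Let $\Psi$ have coordinates $0,\dots,k$ and twist $(\tau_i)$. Put
\[\Psi'_i:=\tau_0(\theta)\,\Psi_i\Psi_0^{-1}\,\tau_0(\theta)^{-1}.\]
This defines a model $\Psi'$ for the twist $(\tau_i\tau_0^{-1})$, with $\Psi'_0=e$. Apply the inductive hypothesis to its coordinates $1,\dots,k$, and then apply Proposition~\ref{prop:step}. Restoring coordinate $0$, we get $\Psi'=b'\psi'$, with $\psi'$ taking values in $\{e\}\times M$. Pairing the convergence in Proposition~\ref{prop:step} with a function $f_0$ shows that $\psi'$ is equidistributed in $M^+$.

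It remains to return to the original twist. Let $K$ be the group consisting of the same pairs $(s,g)$ as $M^+$, for the twist $(\tau_i)$. By Lemma~\ref{lem:fibre}(2), $\mean_K=\mean_{M^+}$. Inside $\R^d\times\hat G^{k+1}$, passing from an element of $M^+$ to the corresponding element of $K$ is left multiplication by $\Delta(\tau_0(\alpha s))^{-1}$. In particular $K=\Gamma\cap\Delta(\T)M^+$.

We have $\Psi=b\psi$, where
\[b:=\Delta(\tau_0(\theta))^{-1}\,b'\,\Delta(\tau_0(\theta)),\qquad\psi:=\Delta(\tau_0(\theta))^{-1}\,\psi'\,\Delta(\tau_0(\theta)\Psi_0).\]
The map $b$ settles in $G^{k+1}$. The map $\psi$ takes values in both $\Gamma$ and the group $\Delta(\T)M^+$, hence in $K$. When $\theta=\theta(t)$, the element $g=\tau_0(\theta)\Psi_0$ lies in $G$, and $\psi(t)$ corresponds to $\psi'(t)\Delta(g)\in M^+$. So $c(\psi(t))=c(\psi'(t))$ for every $c\in\A$, and $\psi$ is equidistributed in $K$. \qed

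\textbf{Proof of Theorem~\ref{thm:main}}\quad First let $G$ be a connected Lie group. Admissible curves lift to admissible curves in its universal cover, so we may assume that $G$ is simply connected. Take the model $\Psi$ of Lemma~\ref{lem:model}. Propositions~\ref{prop:equi} and~\ref{prop:step} give a factorization $\Psi=b'\psi'$. Let $B$ be the limit of $b'$, and put $F_B(z)=F(B(\theta_z)z)$. Then
\[A_T^\Psi F=A_T^{\psi'}F_B+o(1)\to E_MF_B\]
for all $F\in C(Z)$. This proves the theorem for continuous $f_i$. Bounded approximation in $L^2$ gives the general case.

For a general l.c.s.c.\ group, the curves lie in the identity component, so we may assume that $G$ is connected. By the Gleason--Yamabe theorem \cite{MZ}, every neighbourhood of $e$ contains a compact normal subgroup $N$ such that $G/N$ is a Lie group. By strong continuity, the average of $f_i$ over a small $N$ is close to $f_i$ in $L^2$. The $N$-invariant sets define a $G/N$-system, so the Lie case applies to these approximations. \qed

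\textbf{Proof of Theorem~\ref{thm:regular}}\quad Part (1) is the case $r=0$ of part (2), applied to $\phi_i(\cdot,h)$. We prove (2) by induction on $k$, the case $k=0$ being trivial. Pass to the universal cover and take $d=0$. Here `generic' means outside a countable union of proper subvarieties.

Put $\phi=(\phi_1,\dots,\phi_k)$ and $K=\langle\Delta G\cup\img\phi\rangle\le G^k$. Apply the inductive hypothesis to the maps $\phi_i\phi_1^{-1}$, $i\ge2$. It shows that each $c\in\A$ has Ces\`aro limit $\mean_K(c)$ along $\phi(\cdot,h)$ for generic $h$. This holds simultaneously on any separable subset of $\A$. For a fixed system $X$ and finitely many groups $M$, the proof of Proposition~\ref{prop:step} uses equidistribution only on such a subset. We repeat that proof with groups $M$ independent of $h$.

Suppose that (\ref{eq:char}) holds for $X$, $M$ and generic $h$. If $(\partial_t\phi)\phi^{-1}$ does not vanish identically modulo $\fr m$, let $t^nV(h)$ be its top term in $t$. Then $V$ is a nonzero polynomial map, and its values are real by Lemma~\ref{lem:fast}. Let $M'/M$ be the closed normal subgroup generated by their one-parameter subgroups.

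For a subspace $W$ spanned by some values of $V$, let $\Pi_W$ project onto the $M$-invariant vectors fixed by $\exp W$. By Lemma~\ref{lem:mautner}, $\Pi_W\Pi_{W'}=\Pi_{W+W'}$, and the span of all the values gives $P_{M'}$. Consider the subspaces $W$ that are maximal subject to $\Pi_W\ne P_{M'}$. The corresponding nonzero projections $\Pi_W-P_{M'}$ are mutually orthogonal, so there are only countably many such $W$. For generic $h$, the vector $V(h)$ is nonzero and lies in none of them, so $\Pi_{\R V(h)}=P_{M'}$. Step 1 of Proposition~\ref{prop:step} then gives (\ref{eq:char}) for $M'$ and generic $h$.

After finitely many repetitions, $(\partial_t\phi)\phi^{-1}$ lies in $\fr m$. Since $\phi(0,\cdot)\equiv e$, the map $\phi$ then takes values in $M$. Step 3 shows that the averages converge to $E_MF$ for generic $h$. Take $X=(\prod_iX_i,\lambda)$. For generic $h$ the limit coupling is invariant under $M^+\supseteq H$, and it lies in the closed convex hull of the $H$-orbit of $\lambda$. By Theorem~\ref{thm:hull} it equals $\lambda^H$. \qed

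\section{Further questions}\label{sec:ques}

\subsection{Pointwise convergence}

Our arguments take place in $L^2$ and do not give convergence almost everywhere. That question, also raised in \cite{Aus}, is not settled here even for $G=\R$.

\subsection{Integer times}

Does Theorem~\ref{thm:main} hold with the integral replaced by a sum over integers? The introduction showed that it does for one-parameter subgroups. For nonlinear polynomials, the limit measure on $X^k$ need not be invariant under the group generated by the curve, as the example of squares modulo $4$ in \cite{Aus} shows. So the unitary representation used in Section~\ref{sec:proof} is not available, and we have no proof in that setting.

\appendix

\section{Polynomial maps into general Lie groups}

Put $\nabla_h\phi(t)=\phi(t+h)\phi(t)^{-1}$.

\begin{prop}\label{prop:leib}
Let $G$ be a connected Lie group, and let $\phi:\R\to G$ be continuous. If $\nabla_{h_0}\cdots\nabla_{h_d}\phi\equiv e$ for all $h_0,\dots,h_d$, then $\phi$ is admissible.
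\end{prop}

\textbf{Proof}\quad The identity lifts to the universal cover by continuity, and is unchanged by right translation of $\phi$. So assume that $G$ is simply connected and $\phi(0)=e$.

\quad\textbf{Step 1}\quad We show by induction on $d$ that $\phi$ is smooth and that $\xi=\phi'\phi^{-1}$ is a polynomial of degree less than $d$. The case $d=0$ is trivial.

By induction, each $\nabla_h\phi$ has a polynomial logarithmic derivative $\xi_h$ of degree less than $d-1$. Fix a norm on these polynomials. The sets $\{h:|\xi_h|\le n\}$ are closed, so by Baire's theorem $\xi_h$ is bounded on some interval $I$. By Ado's theorem, $G$ has a matrix representation that is faithful on $\fr g$. In it,
\[\int_I\phi(t+h)\,dh=\Big(\int_I\nabla_h\phi(t)\,dh\Big)\phi(t).\]
If $I$ is short, the bracket is smooth and invertible near any given $t$. The left side has one more derivative than $\phi$, so $\phi$ is smooth. Differentiating the hypothesis at $h_d=0$ shows that the $d$-fold additive differences of $\xi$ vanish. This completes the induction.

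\quad\textbf{Step 2}\quad Let $\zeta=\phi^{-1}\phi'$, and let $\fr h$ be the Lie algebra generated by its values. We may regard $\phi$ as a curve in the simply connected group $H$ with Lie algebra $\fr h$. The function
\[\Ad\phi(s)\,\zeta(t)=\xi(s)-\xi_{s-t}(t)\]
is killed by $(\partial_s+\partial_t)^d$. It also has finite rank, meaning that it is a finite sum of products of a function of $s$ and a function of $t$.

Any smooth finite-rank $f(s,t)$ killed by a power of $\partial_s+\partial_t$ is a combination of functions $s^mt^ne^{as+ct}$ with $a,c\in\C$. Indeed, by induction $(\partial_s+\partial_t)f$ is such a combination, and it has a primitive of the same form. Subtracting this primitive from $f$ leaves a finite-rank function of $s-t$. Its translates span a finite-dimensional space, so it satisfies a linear differential equation with constant coefficients.

Since the values of $\zeta$ generate $\fr h$, the entries of $\Ad\phi(t)|_{\fr h}$ are combinations of functions $t^ne^{ct}$. Call a curve starting at $e$ \textbf{elementary} if its adjoint has this form and its logarithmic derivative is polynomial.

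\quad\textbf{Step 3}\quad For an elementary curve, write $\Ad\phi=\sum_cP_c(t)e^{ct}$ with $P_c$ polynomial. Each summand solves $y'=(\ad\xi)y$, because $\xi$ is polynomial. So $\fr h_\C$ is graded by the spaces
\[\fr h_c=\{v:e^{-ct}\Ad\phi(t)v\text{ is polynomial}\}.\]
Let $B$ be the derivation of $\fr h$ that equals $c$ on $\fr h_c$. Then $\Ad\phi(t)\,e^{-tB}$ is polynomial.

Suppose that $\fr h$ is semisimple. Then $B=\ad B_1$ for some $B_1\in\fr h$, and $r(t)=\phi(t)\exp(-tB_1)$ is regular. The polynomial curve $\Ad r$ lifts to a polynomial curve in the simply connected complex algebraic group, because the affine line has no nontrivial finite unramified covers. Hence $r$ is polynomial in every finite-dimensional representation.

Suppose instead that $\fr h$ is solvable. Choose a complete flag of ideals in $\fr h_\C$, with roots $\beta$. On a one-dimensional quotient of the flag, $\Ad\phi$ acts by $\exp\int_0^t\beta(\xi)$. So $\beta(\xi)$ is constant, and $B$ acts there by that constant. Let $B_1$ be the $\fr h_0$-component of $\xi(0)$. The other components lie in $[\fr h,\fr h]_\C$, so $\beta(B_1)=\beta(\xi)$ for every root. Thus $\ad B_1-B$ is nilpotent and commutes with $B$.

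It follows that $\phi(t)\exp(-tB_1)$ has a polynomial logarithmic derivative, which is killed by every root and so lies in the nilradical. Integrating successively along a Mal'cev basis expresses this curve as a polynomial word. So $\phi$ is a polynomial word.

In general, take a Levi decomposition $H=S\ltimes H_1$. The projection of $\phi$ to $S$ is elementary, so it equals $r(t)\exp(tB_1)$ as in the semisimple case. Since $r$ is polynomial in every representation, it is regular in both $H$ and $G$. The curve $r^{-1}\phi$ is elementary in the solvable group with Lie algebra $\Lie H_1+\R B_1$, so it is a polynomial word. Hence $\phi$ is admissible. \qed

\begin{thebibliography}{99}

\bibitem{AusNon} T.~Austin, On the norm convergence of nonconventional ergodic averages, \emph{Ergodic Theory Dynam. Systems} 30 (2010), 321--338.

\bibitem{AusRd} T.~Austin, Norm convergence of continuous-time polynomial multiple ergodic averages, arXiv:1103.0223.

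\bibitem{Aus} T.~Austin, Equidistribution of joinings under off-diagonal polynomial flows of nilpotent Lie groups, arXiv:1105.5612.

\bibitem{BL} V.~Bergelson and A.~Leibman, Failure of the Roth theorem for solvable groups of exponential growth, \emph{Ergodic Theory Dynam. Systems} 24 (2004), 45--53.

\bibitem{BLM} V.~Bergelson, A.~Leibman and C.~G.~Moreira, From discrete- to continuous-time ergodic theorems, arXiv:1109.1800.

\bibitem{BSX} M.~Bersudsky, N.~A.~Shah and H.~Xing, Equidistribution of polynomially bounded o-minimal curves in homogeneous spaces, arXiv:2407.04935.

\bibitem{DM} L.~van den Dries and C.~Miller, On the real exponential field with restricted analytic functions, \emph{Israel J. Math.} 85 (1994), 19--56.

\bibitem{HSX} W.~Huang, S.~Shao and R.~Xiao, Pointwise convergence of some continuous-time polynomial ergodic averages, arXiv:2310.16780.

\bibitem{Liu} Z.~Liu, Norm convergence of generalized polynomial ergodic averages, arXiv:2612.02228.

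\bibitem{MZ} D.~Montgomery and L.~Zippin, \emph{Topological Transformation Groups}, Interscience, 1955.

\bibitem{Moo} C.~C.~Moore, The Mautner phenomenon for general unitary representations, \emph{Pacific J. Math.} 86 (1980), 155--169.

\bibitem{Moz} S.~Mozes, Mixing of all orders of Lie groups actions, \emph{Invent. Math.} 107 (1992), 235--241.

\bibitem{Pot} A.~Potts, Multiple ergodic averages for flows and an application, arXiv:0910.3687.

\bibitem{PS} C.~Pugh and M.~Shub, Ergodic elements of ergodic actions, \emph{Compositio Math.} 23 (1971), 115--122.

\bibitem{Sha} N.~A.~Shah, Limit distributions of polynomial trajectories on homogeneous spaces, \emph{Duke Math. J.} 75 (1994), 711--732.

\bibitem{Tao} T.~Tao, Norm convergence of multiple ergodic averages for commuting transformations, \emph{Ergodic Theory Dynam. Systems} 28 (2008), 657--688.

\bibitem{Var} V.~S.~Varadarajan, Groups of automorphisms of Borel spaces, \emph{Trans. Amer. Math. Soc.} 109 (1963), 191--220.

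\bibitem{Wal} M.~N.~Walsh, Norm convergence of nilpotent ergodic averages, \emph{Ann. of Math.} 175 (2012), 1667--1688.

\bibitem{ZK} P.~Zorin-Kranich, Norm convergence of multiple ergodic averages on amenable groups, arXiv:1111.7292.

\end{thebibliography}

\end{document}
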